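# The critical dimension of the Bernoulli problem for the p-Laplacian is eight when p is close to one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for $p>1$ close to $1$, free boundaries of minimizers of the one-phase Bernoulli problem for the $p$-Laplacian have no singular points in dimensions $n\le7$. We also construct a singular minimizing cone in $\mathbb R^8$. The critical dimension is therefore exactly $8$, whereas it is $7$ for the Laplacian. The regularity result extends to the $p(x)$-Laplacian. The main step is a flatness theorem whose threshold does not degenerate as $p\to1$.

## 1. Introduction

For $n\ge2$ and $p>1$, consider
$$J(u;D)=\int_D\big(|\nabla u|^p+(p-1)\chi_{\{u>0\}}\big)\,dx .$$
A *minimizer* is a function $u\ge0$ that minimizes $J$ under compactly supported perturbations. It solves $\Delta_pu=0$ in $\{u>0\}$, with $|\nabla u|=1$ on the free boundary $\Gamma=\partial\{u>0\}$. A *global minimizer* is a minimizer in $\mathbb R^n$ with $\Gamma\ne\emptyset$. The basic examples are the *half-space solutions* $((x-x_0)\cdot e)^+$ with $|e|=1$.

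Let $\operatorname{Sing}(u)$ be the set of points of $\Gamma$ near which $\Gamma$ is not a $C^{1,\gamma}$ hypersurface. The *critical dimension* is the first dimension in which singular points occur.

### Previous results

For $p=2$ the critical dimension is $7$. Regularity in lower dimensions is due to Alt–Caffarelli [AC], Weiss [W], Caffarelli–Jerison–Kenig [CJK], Jerison–Savin [JS] and, for $n=5,6$, a recent OpenAI preprint (see the survey [FR]). De Silva and Jerison [DJ] found a singular minimizer in $\mathbb R^7$. Regularity for $p=2$ passes to exponents near $2$ by compactness; see for example [FS].

Much less is known for other exponents, where Weiss's monotonicity formula is not available.

- Danielli and Petrosyan proved that $\mathcal H^{n-1}(\operatorname{Sing}u)=0$ [DP1], and that $\operatorname{Sing}u=\emptyset$ when $n=2$ and $p>2-\varepsilon_0$ [DP2].
- Fernández Bonder, Martínez and Wolanski [FMW] extended the first result to Lipschitz minimizers with variable exponent. Lederman and Wolanski [LW] proved Lipschitz continuity without the restriction $p(x)\ge2$.
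- The best general result is due to De Rosa, Neumayer and Yu [DNY]. For every $p$ there are no singular points in the plane, and $\mathcal H^{n-2-\eta}(\operatorname{Sing}u)=0$ for some $\eta>0$. They also announce a singular minimizer in $\mathbb R^3$ for a different quasilinear energy.

To our knowledge, full regularity was not known even in $\mathbb R^3$ for any $p$ outside a small neighbourhood of $2$.

### New results

**Theorem A.** There is $p_0>1$ such that the following holds for $1<p<p_0$.

1. If $n\le7$, every global minimizer is a half-space solution, and the free boundary of every minimizer is an analytic hypersurface.
2. In $\mathbb R^8$ there is a one-homogeneous, $O(4)\times O(4)$-invariant global minimizer whose free boundary is singular at the origin.

In particular, the critical dimension depends on $p$. The next theorem treats the functional of [FMW], and includes constant exponents.

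**Theorem B.** Let $p(\cdot)$ be Lipschitz with $1<p_{\min}\le p\le p_{\max}<\infty$. Let $\lambda(\cdot)$ be Hölder continuous and bounded between positive constants. Let $u\ge0$ be a local minimizer of
$$\int \Big(\frac{|\nabla u|^{p(x)}}{p(x)}+\lambda(x)\chi_{\{u>0\}}\Big)\,dx .$$

1. If $n\le7$, then $\operatorname{Sing}(u)\cap\{p<p_0\}=\emptyset$.
2. If $n\ge8$ and $\varepsilon>0$, then $\mathcal H^{n-8+\varepsilon}(\operatorname{Sing}(u)\cap\{p<p_1\})=0$, where $p_1>1$ depends only on $n$ and $\varepsilon$.

The cone of Theorem A, extended trivially to $\mathbb R^n$, is a minimizer with a singular set of dimension $n-8$. So the number $8$ in Theorem B is optimal. The thresholds $p_0$ and $p_1$ come from compactness arguments and are not explicit. We make no claim for larger exponents.

### Method

In Section 3 we show that free boundaries of global minimizers converge to area-minimizing boundaries as $p\to1$. This alone does not give regularity, because the ellipticity ratio of $\Delta_p$ is $p-1$ and the thresholds in the known flatness theorems depend on $p$. Sections 4 and 5 prove a Liouville theorem with a uniform threshold, and Section 6 deduces regularity. Section 7 constructs the cone.

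Transferring regularity from minimal surfaces through uniform estimates has precedents in [CV, DS]. Normalizing by a supremum over all points and scales is in the spirit of [Si]. The viscosity linearization is in the spirit of [De], and the sliding argument in Section 7 follows the strategy of [DJ].

## 2. Preliminaries

Throughout, we write
$$m=p-1\in(0,1],\qquad \Omega=\{u>0\},\qquad K=\{u=0\},\qquad d=\operatorname{dist}(\cdot,K).$$
Constants $c,C$ do not depend on $p$ unless this is indicated.

We use the following facts for a fixed exponent. They are in [DP1]; see also [FMW, Theorems 1.2, 6.3, 8.3 and Lemmas 7.1, 7.2, 7.5] and [LW].

**(F1)** A minimizer is locally Lipschitz. It is $p$-harmonic in $\Omega$, hence $C^1$ there and smooth where $\nabla u\neq0$. The set $K$ has locally finite perimeter, its reduced boundary $\partial^*K$ is dense in $\Gamma$, and $\Delta_pu=\mathcal H^{n-1}\llcorner\partial^*K$. A global minimizer is globally Lipschitz and satisfies $u\ge c(n,p)\,d$.

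**(F2)** At every $x_0\in\Gamma$, $\limsup_{\Omega\ni x\to x_0}|\nabla u(x)|=1$.

**(F3)** Blow-ups at free boundary points subconverge to global minimizers. So do arbitrary rescalings of a global minimizer centred on $\Gamma$. The free boundaries converge locally in Hausdorff distance, and the positivity sets converge in $L^1_{\rm loc}$. In the setting of Theorem B, a blow-up at $x_0$ is a constant multiple of a global minimizer with exponent $p(x_0)$.

**(F4)** Flat free boundaries are regular. In particular, singular points of a blow-up sequence can accumulate only at singular points of the limit. This also holds in the setting of Theorem B.

For perimeter minimizers and $\Lambda$-minimizers we use the standard theory in [Ma, Part III]. In particular, entire minimizing boundaries are hyperplanes when $n\le7$, and singular sets have dimension at most $n-8$.

**Lemma 2.1.** Let $x_0\in\Gamma$, and let $\varphi$ be smooth near $x_0$ with $\varphi(x_0)=0$ and $\nabla\varphi(x_0)\ne0$.

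(a) If $u\ge\varphi$ near $x_0$, then $|\nabla\varphi(x_0)|\le1$.

(b) If $u\le\varphi^+$ near $x_0$, then $|\nabla\varphi(x_0)|\ge1$.

Part (b) requires only that $u$ be continuous and minimal near $x_0$ among competitors $0\le v\le u$.

*Proof.* Part (a) follows from (F2).

For (b), suppose that $|\nabla\varphi(x_0)|<1$. Replace $\varphi$ by $(1+\varepsilon)\varphi-\Lambda\varphi^2+|x-x_0|^4$, with $\varepsilon$ small and $\Lambda$ large. In a small ball we then have $|\nabla\varphi|<1$ and $\Delta_p\varphi<0$, and $u\le\varphi-|x-x_0|^4$ on $\Omega$.

For small $\tau>0$ put $v=\min\{u,(\varphi-\tau)^+\}$. Then $u-v$ is nonzero and compactly supported in the ball. We use convexity on $\{u>v>0\}$ and the inequality $|\nabla u|^p+m\ge p|\nabla u|$ on $\{u>v=0\}$. This gives
$$J(u)-J(v)\ge p\int|\nabla\varphi|^{p-2}\nabla\varphi\cdot\nabla(u-v)=-p\int(u-v)\Delta_p\varphi>0,$$
a contradiction. ∎

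**Lemma 2.2.** Every global minimizer satisfies $|\nabla u|\le1$.

*Proof.* Let $S=\sup_\Omega|\nabla u|$. Take points at which $|\nabla u|\to S$, and rescale so that they have distance one from $\Gamma$. By (F1), (F3) and interior $C^{1,\gamma}$ estimates, we obtain a global minimizer $v$ with $|\nabla v|\le S$ and $\nabla v=Se$ at some point of $\{v>0\}$, where $|e|=1$. The strong maximum principle for $\partial_ev$ shows that $\{\nabla v=Se\}$ is open and closed in $\{v>0\}$. Now (F2) gives $S\le1$. ∎

For a global minimizer define
$$M=M(u)=\sup_\Omega\frac du\in[1,\infty),\qquad\text{so that}\qquad u\le d\le Mu .$$

## 3. Uniform estimates as $p\to1$

In this section $u$ is a global minimizer, and balls may have any centre. Testing the equation with $\min(u,T)$ times a cutoff gives
$$\int_{B_R\cap\{u<T\}}|\nabla u|^p\le CTR^{n-1}.\tag{3.1}$$
We also use the elementary inequality
$$0\le s-s^p\le m\qquad(0\le s\le1).\tag{3.2}$$

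**Lemma 3.1.** Let $V(T,R)=|B_R\cap\{0<u<T\}|$. There is $c_0=c_0(n)>0$ such that
$$V(T,R)\le CTR^{n-1}\ \text{ if }T\le c_0mR,\qquad V(T,R)\le Cm(T/m)^n\ \text{ if }T\ge c_0mR .$$

*Proof.* Let $T\le c_0mR$. Put $\zeta(t)=\min\{t,(2T-t)^+\}$. Let $\eta$ be a cutoff between $B_R$ and $B_{2R}$ with $|\nabla\eta|\le1/R$. We use the two competitors
$$v_\pm=u\pm\eta\,\zeta(u).$$
Both are nonnegative and vanish on $K$, and $v_-$ also vanishes on $B_R\cap\{u<T\}$. They differ from $u$ only on $B_{2R}\cap\{0<u<2T\}$, where
$$|\nabla v_\pm|^p\le(1\pm\eta\zeta'(u))^p|\nabla u|^p+6T/R .$$
For $|\xi|\le1$ we have $(1+\xi)^p+(1-\xi)^p\le2^p\le2+2m$. Adding the inequalities $J(u)\le J(v_\pm)$ and using (3.1), we get
$$mV(T,R)\le CmTR^{n-1}+\frac{12T}{R}\,V(2T,2R).$$
This remains valid when $T$ and $R$ are both doubled. The numbers $V_k=2^{-kn}V(2^kT,2^kR)$ are bounded and satisfy
$$V_k\le CTR^{n-1}+12\cdot2^nc_0\,V_{k+1}.$$
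Choosing $12\cdot2^nc_0=1/2$ and iterating proves the first estimate. The second follows by enlarging $R$ to $T/(c_0m)$. ∎

**Lemma 3.2.** For small $m$ we have $mM\le Cm^{1/n}$.

*Proof.* We first check that De Giorgi's lemma is uniform in $p\in(1,2]$: if $w\ge0$ is $p$-harmonic in $B_1$ and $w(0)=1$, then $|B_1\cap\{w<2\}|\ge c(n)$.

For $k\le2$, the Caccioppoli and Hölder inequalities give
$$\int\eta\,|\nabla(k-w)^+|\le4\|\nabla\eta\|_\infty\,|\{w<k\}\cap\operatorname{spt}\eta|.$$
Let $A_i=|\{w<\frac32+2^{-i-1}\}\cap B_{1/2+2^{-i-1}}|$. The $W^{1,1}$ Sobolev inequality gives $A_{i+1}\le C(4^iA_i)^{n/(n-1)}$. If $A_0$ were small, we would obtain $w\ge3/2$ in $B_{1/2}$, which is false.

Now let $x\in\Omega$, $t=u(x)$ and $R=d(x)$. In $B_R(x)$ we have $V(2t,R)\ge cR^n$. For small $m$ this excludes the first case of Lemma 3.1. The second case gives $R^n\le Cm(t/m)^n$, as required. ∎

**Proposition 3.3.** Let $u_j$ be global minimizers with $m_j\to0$. Along a subsequence, $K_j$ converges in $L^1_{\rm loc}$ to a perimeter minimizer $E$, and $\Gamma_j\to\partial E$ locally in Hausdorff distance.

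*Proof.* Put $T=m_j^{1-1/(2n)}$ and $w_j=\min(u_j,T)/T$. Then $m_j/T\to0$, and Lemma 3.1 gives $w_j-\chi_{\Omega_j}\to0$ in $L^1_{\rm loc}$. By (3.1) and (3.2), the $w_j$ are locally bounded in $BV$. So a subsequence converges to $w=1-\chi_E$ for some set $E$.

Let $B$ be a ball, and let $\psi\in C^\infty(\mathbb R^n)$ and $\eta\in C_c^\infty(B)$ take values in $[0,1]$. Set $\tilde w=\eta\psi+(1-\eta)w_j$. Then $T|\nabla\tilde w|\le2$ for large $j$. Compare $u_j$ with $(u_j-T)^++T\tilde w$. We use (3.2) and the bound $(s+t)^p\le s^p+p3^mt$ for $0\le s\le1$, $0\le t\le2$. This yields
$$\int_B|\nabla w_j|\le p_j3^{m_j}\int_B|\nabla\tilde w|+\frac{2m_j}T|B| .$$
In the limit,
$$\int\eta\,|Dw|\le\int\eta\,|\nabla\psi|+\int|\nabla\eta|\,|\psi-w| .$$
Given a compact perturbation $F$ of $E$, take $\eta=1$ near $E\triangle F$ and let $\psi$ run through mollifications of $1-\chi_F$. This shows that $E$ minimizes perimeter.

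Choose $\varepsilon_1<|B_1|/2$ such that a perimeter minimizer with volume at most $\varepsilon_1$ in $B_1$ has zero volume in $B_{1/2}$. By the compactness just proved, for small $m$,
$$|K\cap B_r(x)|\le\varepsilon_1r^n\quad\Longrightarrow\quad|K\cap B_{r/2}(x)|\le\varepsilon_1(r/2)^n,$$
and likewise for $\Omega$. Both sets have density $1/2$ at points of $\partial^*K$, and these points are dense in $\Gamma$. Hence both sets have volume at least $\varepsilon_1r^n$ in every ball $B_r(x)$ with $x\in\Gamma$. Together with $L^1$ convergence, this gives Hausdorff convergence. ∎

## 4. A mean value inequality for almost minimal sets

For a set $E$ of locally finite perimeter, put
$$\Psi(E,B)=\sup\{P(E;B)-P(F;B):F\triangle E\Subset B\}.$$

**Lemma 4.1.** There are $\varepsilon_2,C>0$, depending only on $n$, with the following property. Let $0<r_0<1$ and $\beta>0$ satisfy $\beta\log(2/r_0)\le\varepsilon_2$. Assume that

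- $B_{r_0}\subset E$;
- $|(E\triangle L)\cap B_1|\le\beta$ for some half-space $L$;
- $\Psi(E,B_r)\le\beta^2\log^2(2/r)\,r^{n-1}$ for $0<r\le1$.

Then $|E\cap B_r|\ge\big(\frac12-C\beta\log\frac2r\big)|B_r|$ for $0<r\le1$.

*Proof.* Let $f(r)=r^{-n}\inf_L|(E\triangle L)\cap B_r|$, where the infimum is over all affine half-spaces. We claim that there is $\theta=\theta(n)\in(0,1/8)$ such that, if $\Psi(E,B_r)\le\varepsilon^2r^{n-1}$ and $f(r)+\varepsilon$ is small, then
$$f(\theta r)\le\tfrac12f(r)+C\varepsilon .\tag{4.1}$$

Take $r=1$. Let $F$ minimize $P(F;B_1)+\varepsilon|F\triangle E|$ subject to $F\triangle E\subset\overline B_{3/4}$. Then $|F\triangle E|\le\varepsilon$, and $F$ is a $\Lambda$-minimizer in $B_{3/4}$ with $\Lambda=\varepsilon$.

If $\partial F$ misses $B_\theta$, then $f(\theta)\le\theta^{-n}\varepsilon$. Otherwise, the regularity theorem for $\Lambda$-minimizers shows that $\partial F\cap B_{1/2}$ is a graph with small $C^{1,1/4}$ norm over the boundary of an optimal half-space. Its mean curvature is at most $\varepsilon$ in absolute value. Linear Schauder estimates bound its $C^{1,1/4}$ norm in $B_{1/4}$ by $C(f(1)+\varepsilon)$. Comparing with a tangent plane gives
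$$f(\theta)\le C\theta^{1/4}(f(1)+\varepsilon)+\theta^{-n}\varepsilon .$$
This proves (4.1). Iterating it, we obtain $f(r)\le C\beta\log(2/r)$ for $r_0\le r\le1$.

Let $D(r)=(\frac12-|E\cap B_r|/|B_r|)^+$. For a half-space, the corresponding quantity satisfies $D_L(r/2)\ge\min\{\frac32D_L(r),c(n)\}$. Therefore
$$\min\{\tfrac32D(r),c(n)\}\le D(r/2)+Cf(r).$$
Since $D=0$ on $(0,r_0]$, induction from small radii to large ones gives $D(r)\le\frac23D(r/2)+C\beta\log(2/r)$. Summing the resulting series proves the lemma. ∎

## 5. A Liouville theorem uniform in $p$

For $x\in\Gamma$, we say that $K$ is *$\varepsilon$-flat in $B_r(x)$* if, for some unit vector $e$,
$$B_r(x)\cap\{(y-x)\cdot e<-\varepsilon r\}\subset K,\qquad B_r(x)\cap\{(y-x)\cdot e>\varepsilon r\}\subset\Omega .$$
Let $a=a(u)$ be the least $\varepsilon$ for which this holds for all $x\in\Gamma$ and $r>0$. Let $e(x,r)$ be a corresponding direction. Both $a$ and $M$ are invariant under rigid motions and under $u\mapsto u(r\,\cdot)/r$.

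**Theorem 5.1.** There is $\delta=\delta(n)>0$ such that every global minimizer with $m\le\delta$ and $a\le\delta$ is a half-space solution.

Suppose not. Take a sequence of counterexamples with $m,a\to0$. We omit the index and pass to subsequences freely. Assume that $1/M\to\mu\in[0,1]$, and set
$$(b_0,T)=\begin{cases}\big(\sqrt{mM},\ \sqrt{m/M}\big)&\text{if }\mu<1,\\[2pt]\big(\sqrt m\,(M-1),\ \sqrt m\big)&\text{if }\mu=1.\end{cases}$$
By Lemma 3.2, $b_0\to0$. When $\mu<1$ we have $b_0=MT=m/T$. We cannot have $a=b_0=0$, since then $K$ is a half-space and $u=d$.

### Step 1. The limiting graph

Let $b>0$ satisfy $b\to0$ and $a\le Cb$. Choose coordinates with $0\in\Gamma$ and $e(0,1)=e_n$. The directions of two nested balls of comparable radii differ by at most $Ca$. Chaining balls, we find for $R\ge2$ and $x,y\in\Gamma\cap B_R$ that
$$|x_n-y_n|\le Cb\,|x-y|\,\big(\log R+\big|\log|x-y|\big|\big).$$
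In $B_R$, points with $x_n>C_Rb$ lie in $\Omega$, and points with $x_n<-C_Rb$ lie in $K$.

By the Arzelà–Ascoli argument there is $h\in C(\mathbb R^{n-1})$ such that
$$x_n=bh(x')+o(b)\ \text{ on }\Gamma,\qquad h(0)=0,\qquad |h(x')|\le C(1+|x'|)\log(2+|x'|).$$
Here and below, errors are uniform on bounded sets. By the growth bound, $h$ is linear if it is harmonic.

Comparing a point $x\in\overline\Omega$ with a free boundary point directly below it gives
$$x_n-bh(x')\ge d(x)-o(b)\ge u(x)-o(b).\tag{5.1}$$
Comparing it also with a nearest free boundary point gives
$$x_n-bh(x')=d(x)+o(b)\quad\text{wherever }x\in\overline\Omega\text{ and }d(x)=o(1).\tag{5.2}$$

### Step 2. Contact inequalities

For a smooth function $\Phi(x',t)$, put $Z(x)=x_n-\Phi(x',u(x))$. At a critical point of $Z$ in $\Omega$ we have $\Phi_t\nabla u=(-\nabla'\Phi,1)$. Hence $u$ is smooth near that point, and Lemma 2.2 gives
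$$|\Phi_t|\ge1.\tag{5.3}$$
The equation for $u$ reads $(I-(1-m)\nu\otimes\nu):D^2u=0$, where $\nu=\nabla u/|\nabla u|$. At the critical point, applying the same operator to $-Z$ gives
$$\mathcal E[\Phi]=\Delta'\Phi-(1-m)\frac{D'^2\Phi(\nabla'\Phi,\nabla'\Phi)}{1+|\nabla'\Phi|^2}-2m\frac{\nabla'\Phi_t\cdot\nabla'\Phi}{\Phi_t}+m(1+|\nabla'\Phi|^2)\frac{\Phi_{tt}}{\Phi_t^2}.$$
Consequently,
$$\mathcal E[\Phi]\ge0\text{ at local maxima of }Z\text{ in }\Omega,\qquad\mathcal E[\Phi]\le0\text{ at local minima.}\tag{5.4}$$
If $Z|_{\overline\Omega}$ has a local minimum at a point of $\Gamma$, then the implicit function theorem and Lemma 2.1(b) give
$$\Phi_t\le\sqrt{1+|\nabla'\Phi|^2}\quad\text{at that point.}\tag{5.5}$$

### Step 3. We have $a\le Cb_0$

Otherwise $b_0=o(a)$. Take $b=a$, and normalize so that $K$ is not $(a/2)$-flat in $B_1$. We show that $h$ is harmonic. It is then linear, so $K$ is $o(a)$-flat in $B_1$, a contradiction.

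Let $Q$ be a quadratic polynomial such that $h-Q$ has a strict local maximum at $x_0'$.

If $\mu<1$, take $\Phi=bQ+\varphi(t)$ with $\varphi(t)=-T\log\sin(\pi t/T)$. On $\{0<u<T\}$ we have $d\le MT=o(b)$, so
$$Z=b(h-Q)-\varphi(u)+o(b).$$
The function $\varphi\ge0$ vanishes at $T/2$ and tends to $+\infty$ at $0$ and $T$. Thus $Z$ has a local maximum in $\{0<u<T\}$ with $x'$ near $x_0'$. Since $\varphi''=(\pi^2+\varphi'^2)/T$, (5.3) and (5.4) give
$$0\le b\Delta Q+o(b)+Cm/T=b\Delta Q+o(b).$$

If $\mu=1$, take $\Phi=bQ+t+\varepsilon b(2t/T-1)^2$. On $\{u\le T\}$ we have $d-u\le(M-1)T=o(b)$, so on $\overline\Omega\cap\{u\le T\}$,
$$Z=b\big(h-Q-\varepsilon(2u/T-1)^2\big)+o(b).$$
Again $Z$ has a local maximum in $\{0<u<T\}$. By (5.3) and (5.4), $\Delta Q+8\varepsilon\ge0$ for every $\varepsilon>0$.

In both cases $\Delta Q\ge0$. Changing the sign of $\varphi$ or $\varepsilon$ treats local minima. Hence $h$ is harmonic.

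### Step 4. Normalization and superharmonicity of $h$

From now on $b=b_0>0$. Choose $x_*\in\Omega$ with
$$\frac{d(x_*)/u(x_*)-1}{M-1}\to1 .$$
Place the origin at a free boundary point nearest to $x_*$, and rescale so that $u(x_*)=T$. Then $x_*\to0$. Apply Step 1 with this normalization.

We claim that $h$ is superharmonic. Let $h-Q$ have a strict local minimum, equal to $0$, at $x_0'$. Take
$$\Phi=bQ+t+\varepsilon b(\tau-2\tau^2),\qquad\tau=t/\sqrt m .$$
Minimize $Z$ on $\overline\Omega\cap\{|x'-x_0'|\le r,\ |x_n|\le1,\ u\le\sqrt m\}$, with $r$ small and then $\varepsilon>0$ small.

At a free boundary point over $x_0'$ we have $Z=o(b)$. By (5.1), $Z\ge cb$ where $|x'-x_0'|=r$, $|x_n|=1$ or $u=\sqrt m$. The minimum is not on $\Gamma$, because there $\Phi_t=1+\varepsilon b/\sqrt m$ and $|\nabla'\Phi|=O(b)$, which violates (5.5). So (5.3) and (5.4) give $\Delta Q\le4\varepsilon$. The claim follows.

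### Step 5. The case $\mu=1$ is impossible

Put $v(x',\tau)=u(x',\sqrt m\,\tau)/\sqrt m-\tau$ and $w=-v/(M-1)$. Thus $w=(x_n-u)/b$. Since $b/\sqrt m\to0$, compact subsets of $\{\tau>0\}$ eventually correspond to subsets of $\Omega$. On them, (5.2) gives
$$h-o(1)\le w\le h+\tau+o(1).$$
In particular $v\to0$. The point corresponding to $x_*$ tends to $(0,1)$, and $w\to1$ there.

With $G=m|\nabla'v|^2+(1+v_\tau)^2$, the equation becomes
$$\Delta'v+v_{\tau\tau}+\frac{1-m}{G}\Big(|\nabla'v|^2v_{\tau\tau}-2(1+v_\tau)\nabla'v\cdot\nabla'v_\tau-mD'^2v(\nabla'v,\nabla'v)\Big)=0 .$$
For small gradients, its coefficients are smooth and uniformly elliptic, uniformly in $m$. Savin's theorem [Sa, Theorem 1.1] states that viscosity solutions of such an equation with sufficiently small $L^\infty$ norm have small interior $C^{2,\gamma}$ norm. Linear Schauder estimates then show that $w$ converges to a harmonic function $w_\infty$ in $\{\tau>0\}$.

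The function $w_\infty-h-\tau\le0$ is subharmonic by Step 4, and it vanishes at $(0,1)$. Hence $w_\infty=h+\tau$. So $h$ is harmonic, and therefore linear.

Now take
$$\Phi=t+b\Big(h(x')-\frac{|x'|^2}{8n}+\frac{\tau+\tau^2}4\Big),\qquad\tau=t/\sqrt m .$$
Minimize $Z$ on $\overline\Omega\cap\{|x'|^2\le8n,\ |x_n|\le1,\ u\le\sqrt m\}$. We have $Z(0)=0$. On the lateral boundary and where $|x_n|=1$, (5.1) gives $Z\ge(\frac12-o(1))b$. The same bound holds where $u=\sqrt m$, because $w_\infty=h+\tau$. By (5.5), the minimum is not on $\Gamma$. Finally,
$$\mathcal E[\Phi]=b\Big(\frac12-\frac{n-1}{4n}+o(1)\Big)>0,$$
which contradicts (5.4).

### Step 6. Level sets have no thin spikes

From now on $\mu<1$, so $b=MT=m/T$.

**Lemma 5.2.** Fix $0<t_1<t_2$. Let $x,y$ be bounded sequences with $|x-y|\to0$ and $x_n,y_n=O(b)$. If $u(x)\le t_1T$ and $u(y)\ge t_2T$, then $y_n\ge x_n-o(b)$.

*Proof.* Let $X=|\nabla u|^{p-2}\nabla u$, so that $|X|\le1$. Let $\nu_K$ be the outer normal of $K$.

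*The excess of $K$.* For $z\in\Gamma$, $r>0$ and $e=e(z,4r)$, we claim that
$$\int_{\partial^*K\cap B_r(z)}(1-e\cdot\nu_K)\le Cb^2r^{n-1}.\tag{5.6}$$
For this computation take $z=0$, $r=1$ and $e=e_n$. Let $\beta=Cb\ge4a$. Choose $\psi(x')$ with values in $[-2\beta,2\beta]$, equal to $2\beta$ for $|x'|\le1$ and to $-2\beta$ for $|x'|\ge2$, and with $|\nabla\psi|\le C\beta$. Put $f=(\psi-x_n)^+$. Its restriction to $\overline\Omega\cap B_4$ is supported in $B_3$.

Integrating in $B_4$, (F1) and the divergence theorem give
$$\int_{\partial^*K}f\,(1-e_n\cdot\nu_K)=\int_\Omega(\partial_nf-X\cdot\nabla f)\le\int_{\Omega\cap\{f>0\}}\Big(\sqrt{1+|\nabla\psi|^2}-1\Big)\le C\beta^3 .$$
Since $f\ge\beta$ on $\Gamma\cap B_1$, this proves (5.6).

*Almost minimality of sublevel sets.* Let $B$ be a ball of radius $r$ centred in $\Omega$. If $B$ meets $\Gamma$, extend $X$ into $K$ by the vector $e$ given by (5.6) for a ball of radius $2r$ containing $B$. The extended field has length at most one, is continuous in $\Omega$, and has divergence $(1-e\cdot\nu_K)\mathcal H^{n-1}\llcorner\partial^*K$.

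Let $E_t=\{u\le t\}$ and $F\triangle E_t\Subset B$. Integrate the divergence of a mollification of this field against $\chi_{E_t}-\chi_F$, and pass to the limit. For almost every $t>0$ we obtain
$$\int_{\{u=t\}\cap B}|\nabla u|^m\le P(F;B)+Cb^2r^{n-1}.$$
Therefore
$$\Psi(E_t,B)\le\int_{\{u=t\}\cap B}(1-|\nabla u|^m)+Cb^2r^{n-1}.\tag{5.7}$$

For $z\in\Gamma$ and every $\rho>0$, the perimeter of $K$ in $B_\rho(z)$ is comparable to $\rho^{n-1}$. The upper bound follows from (F1) and $|X|\le1$, and the lower bound from flatness. A covering argument then gives $|B\cap\{0<d\le t_2b\}|\le Cbr^{n-1}$. By the coarea formula and (3.2),
$$\frac1T\int_0^{t_2T}\!\!\int_{\{u=t\}\cap B}(1-|\nabla u|^m)\,d\mathcal H^{n-1}dt\le\frac mT\,Cbr^{n-1}=Cb^2r^{n-1}.$$

Sum this estimate over the balls $B_{2^{-k}}(x)$ and $B_{2^{-k}}(y)$, $k\ge0$, with weights $2^{k(n-1)}(k+1)^{-2}$. By (5.7), there is $t$ in the middle third of $(t_1T,t_2T)$ such that $E=E_t$ satisfies
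$$\Psi(E,B_r(z))\le Cb^2\log^2(2/r)\,r^{n-1}\qquad(0<r\le1,\ z\in\{x,y\}).$$

*Conclusion.* Since $u$ is $1$-Lipschitz, $B_{cT}(x)\subset E$ and $B_{cT}(y)\cap E=\emptyset$. On bounded sets, $E$ differs from $L=\{z_n<0\}$ only in a slab $\{|z_n|\le Cb\}$. Lemma 3.2 gives $T\ge m$ and $b\le Cm^{1/(2n)}$, so $b\log(1/T)\to0$.

We may therefore apply Lemma 4.1 to $E$ at $x$ and to its complement at $y$. For fixed $r\in(0,1)$,
$$|E\cap B_r(y)|-|E\cap B_r(x)|\le Cb\,r^n\log(2/r).$$
The slab meets $B_r(x)\triangle B_r(y)$ in volume $o(b)$. So the left side equals
$$|L\cap B_r(y)|-|L\cap B_r(x)|+o(b)=\omega_{n-1}r^{n-1}(x_n-y_n)+o(b).$$
Hence $\limsup(x_n-y_n)/b\le Cr\log(2/r)$. Now let $r\to0$. ∎

### Step 7. The case $\mu<1$ is impossible

The closed sets $\{(x',x_n/b,u(x)/T):x\in\overline\Omega\}$ subconverge, in the sense of Kuratowski, to a closed set $\mathcal G$. For $t>0$ define
$$H(x',t)=\max\{\xi:(x',\xi,t)\in\mathcal G\}.$$
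The fibres are nonempty by the intermediate value theorem on vertical lines. By (5.2) and the choice of $x_*$, the function $H$ is upper semicontinuous and satisfies
$$h(x')\le H(x',t)\le h(x')+t,\qquad H(0,1)=1 .$$

Suppose that a smooth $\varphi$ touches $H$ from above at a point where $\varphi_t>0$. Make the contact strict, and apply (5.4) to $\Phi=b\varphi(x',t/T)$. Since $m/b^2=1/M\to\mu$, we obtain
$$\Delta'\varphi+\mu\,\varphi_{tt}/\varphi_t^2\ge0 .\tag{5.8}$$

Put $g=H-h-t\le0$. Mollifications of $h$ are superharmonic and converge locally uniformly to $h$. So (5.8) implies
$$\Delta'\psi+\mu\,\psi_{tt}/(1+\psi_t)^2\ge0$$
whenever $\psi$ touches $g$ from above at a point where $\psi_t>-1$.

If $\mu>0$, the strong maximum principle gives $g\equiv0$. It applies because Hopf's barrier can be taken with arbitrarily small gradient.

If $\mu=0$, we still have $g(\cdot,1)\equiv0$. Otherwise $g\le-c$ on some cylinder $\{|x'-x_1'|\le\rho,\ |t-1|\le\rho\}$. Take $R>|x_1'|$ and consider
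$$\psi=\varepsilon\big(\Lambda(t-1)^2-|x'-x_1'|^{-n}+R^{-n}\big)\quad\text{on }\{\rho\le|x'-x_1'|\le R,\ |t-1|\le\rho\}.$$
For $\Lambda$ large and $\varepsilon$ small, $g\le\psi$ on the boundary of this region, whereas $g>\psi$ at $(0,1)$. So $g-\psi$ has an interior maximum. This is impossible because $\Delta'\psi<0$.

In either case $H\le h+t$, with equality for $t=1$. By (5.8), $h$ is subharmonic. By Step 4 it is harmonic, hence linear.

Put $\ell=2$ if $\mu>0$ and $\ell=1$ if $\mu=0$. Apply Lemma 5.2 with points $x$ that approximate the graph of $H(\cdot,t)$. Here $t<2$ is arbitrary if $\mu>0$, and $t=1$ if $\mu=0$. We obtain, uniformly on bounded sets,
$$y_n-bh(y')\ge(\ell-o(1))\,b\quad\text{on }\{u=2T\}.\tag{5.9}$$

Choose $0<S_1<S_0<1$ with $2\mu/S_1<\ell$, and put $\gamma=(S_0-S_1)/2$. Define $\varphi$ on $[0,2T]$ by
$$\varphi(0)=0,\qquad 1/\varphi'(t)=S_0-\gamma t/T .$$
Then $\varphi\le2T/S_1=(2\mu/S_1+o(1))b$ and $m\varphi''/\varphi'^2=\gamma b$. Take
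$$\Phi=b\Big(h(x')-\frac{\gamma}{4n}|x'|^2\Big)+\varphi(t).$$
Minimize $Z$ on $\overline\Omega\cap\{|x'|\le R,\ |x_n|\le1,\ u\le2T\}$, with $R$ large and fixed.

We have $Z(0)=0$. By (5.1) and (5.9), $Z>0$ where $|x'|=R$, $|x_n|=1$ or $u=2T$. The minimum is not on $\Gamma$, because $\varphi'(0)=1/S_0>1$ violates (5.5). It is not in $\Omega$ either, because
$$\mathcal E[\Phi]=\gamma b\Big(1-\frac{n-1}{2n}+o(1)\Big)>0 .$$
This contradiction proves Theorem 5.1. ∎

## 6. Proof of the regularity statements

### Dimensions $n\le7$

Entire area-minimizing boundaries are hyperplanes. By Proposition 3.3 and scale invariance, every global minimizer has $a\le\delta$ once $m$ is small. By Theorem 5.1 it is a half-space solution. Facts (F3) and (F4) then exclude singular points. This proves Theorem B(1). For constant $p$, analyticity follows from [KN], which proves Theorem A(1).

### Dimensions $n\ge8$

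**Proposition 6.1.** There are $\delta_1,m_1>0$, depending only on $n$, with the following property. If $u$ is a global minimizer with $m\le m_1$, and $K$ is $\delta_1$-flat in $B_r(x)$, then $x$ is a regular point.

*Proof.* By De Giorgi's theorem there are $\theta\in(0,1/4)$ and $0<\delta_1\le\theta\delta$ such that a perimeter minimizer which is $\delta_1$-flat in $B_1$ is $(\delta_1/4)$-flat in $B_{2\theta}(y)$ for every boundary point $y\in\overline B_{1/2}$.

By Proposition 3.3, for small $m$, $\delta_1$-flatness of $K$ in $B_r(x)$ therefore implies $\delta_1$-flatness in $B_{\theta r}(y)$ for all $y\in\Gamma\cap B_{r/2}(x)$. Iterating, $K$ is $\delta$-flat in $B_\rho(y)$ for all such $y$ and all $\rho\le\theta r$. Thus every blow-up at $x$ has $a\le\delta$. Theorem 5.1 and (F4) conclude the proof. ∎

Let $s=n-8+\varepsilon$, and suppose that $S=\operatorname{Sing}(u)\cap\{p<p_1\}$ has positive $\mathcal H^s$ measure. Then at some $x_0\in S$ the Hausdorff content satisfies
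$$\limsup_{r\to0}r^{-s}\,\mathcal H^s_\infty(S\cap B_r(x_0))\ge c(s).$$
Blow up at $x_0$. By (F4) and the upper semicontinuity of $\mathcal H^s_\infty$ on compact sets, we obtain a global minimizer $v$ with exponent less than $p_1$ and
$$\mathcal H^s_\infty(\operatorname{Sing}(v)\cap\overline B_1)\ge c(s).$$

Suppose that such minimizers existed with exponents tending to $1$. Proposition 3.3 would give a limiting perimeter minimizer $E$. By Proposition 6.1, their singular points could accumulate only at singular points of $\partial E$. Then $\mathcal H^s_\infty(\operatorname{Sing}\partial E)\ge c(s)$, which is impossible because $s>n-8$. This proves Theorem B(2). ∎

## 7. A singular minimizer in $\mathbb R^8$

Write $x=(y,z)\in\mathbb R^4\times\mathbb R^4$, with $|y|=r\cos\theta$ and $|z|=r\sin\theta$. Where $\nabla w\ne0$, put $\nu_w=\nabla w/|\nabla w|$ and $H_w=\operatorname{div}\nu_w$. Then
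$$|\nabla w|^{-m}\Delta_pw=H_w+m\,\partial_{\nu_w}\log|\nabla w|.\tag{7.1}$$

### 7.1. The homogeneous solution

We look for $U=rg(\theta)$ with $g=s\cos\alpha$ and $g'=-s\sin\alpha$. Thus $|\nabla U|=s$ and $\nu=\cos\alpha\,e_r-\sin\alpha\,e_\theta$. Put
$$q=\cos\alpha-\cot2\theta\,\sin\alpha=\frac{\sin(2\theta-\alpha)}{\sin2\theta}.$$
At $r=1$, the level sets of $U$ have principal curvatures
$$\cos\alpha+\sin\alpha\tan\theta,\qquad\cos\alpha-\sin\alpha\cot\theta,\qquad\kappa_1=(1-\alpha')\cos\alpha,\tag{7.2}$$
with multiplicities $3,3,1$. Their sum is $6q+\kappa_1$. Since $(\log s)'=(\alpha'-1)\tan\alpha$, (7.1) shows that $\Delta_pU=0$ is equivalent to
$$\alpha'=1+\frac{6q\cos\alpha}{\cos^2\alpha+m\sin^2\alpha},\qquad(\log s)'=\frac{6q\sin\alpha}{\cos^2\alpha+m\sin^2\alpha}.\tag{7.3}$$

Near $(0,0)$ the first equation reads $\theta\alpha'=7\theta-3\alpha+\dots$, with an analytic right side. By the Briot–Bouquet theorem it has a unique analytic solution with $\alpha(0)=0$. This solution is odd, has $\alpha'(0)=7/4$, and depends analytically on $m$, including at $m=0$. On the line $\alpha=2\theta$ the equation gives $\alpha'=1$. Hence, for $\theta>0$ and as long as $\alpha<\pi/2$,
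$$\alpha<2\theta,\qquad q>0,\qquad\alpha'>1 .$$

**The case $m=0$.** On the curve $\tan\alpha=\frac23\tan2\theta$ the equation gives $\alpha'=3$. The curve itself has slope less than $3$, and initial slope $4/3$. So the solution $\alpha_0$ stays above it, and
$$0<q<\tfrac13\cos\alpha_0\ \text{ on }(0,\pi/4),\qquad\alpha_0\to\pi/2\ \text{ as }\theta\to\pi/4.\tag{7.4}$$
Normalize $g_0(0)=1$. Integrating $g_0'/g_0=-\tan\alpha_0$ gives $g_0^3\le\cos2\theta\le\cos\alpha_0$.

Define $f=(rg_0)^3$ for $|y|\ge|z|$, and extend it by $f(z,y)=-f(y,z)$. Put $U_0=(f^+)^{1/3}$. Then
$$|\nabla f|\le3r^2 .\tag{7.5}$$
The level sets of $f$, with the origin removed, are smooth, connected, unbounded minimal hypersurfaces. We call them *leaves*. They form the Bombieri–De Giorgi–Giusti foliation [BDG].

**The case of small $m>0$.** The solution $\alpha_m$ reaches $\pi/2$ at an angle $\theta_m$, and (7.3) is regular there. Normalize $s(\theta_m)=1$ and extend $U$ by zero for $\theta>\theta_m$. Then $U$ is a classical solution of the Bernoulli problem in $\mathbb R^8\setminus\{0\}$.

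We have $\alpha_m\to\alpha_0$ in $C^1_{\rm loc}([0,\pi/4))$. Since $\alpha_m'\ge1$, it follows that $\theta_m\to\pi/4$. For $\theta$ near $\pi/4$ and $m$ small, $\alpha_m$ is close to $\pi/2$, so $q$ and $|\kappa_1|\le6q$ are uniformly small. Put $N=g(0)\le1$. As $m\to0$, we obtain:

**(i)** On $\overline{\{U>0\}}\cap\partial B_1$, the triples $(x,\nu,\kappa)$ of position, normal and second fundamental form of the level sets are bounded. They accumulate only at the corresponding triples of leaves in $\{f\ge0\}$.

**(ii)** On the same set, $m(|\nabla\log s|+|\nabla\nu|)\to0$ uniformly.

**(iii)** $U/N\to U_0$ locally uniformly, and $N/m\to\infty$.

Statement (ii) follows from (7.3). The denominator there is at least $m$, and it is bounded below independently of $m$ when $\theta$ stays away from $\pi/4$. The convergence in (iii) uses that $g$ is decreasing.

For the last assertion, fix $\Lambda>0$. The interval on which $\cos\alpha_m\le\Lambda m$ has length $O(\Lambda m)$, and on it $(\log s)'\le6q/m=o(1/m)$. So $s\to1$ there, and $N\ge\Lambda m/2$ for small $m$.

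### 7.2. Barriers away from the origin

For a small fixed $\eta>0$, let
$$Y(x)=r^{-7/2}(1-\eta\cos2\theta)\,(y,-z).$$
Then $Y\cdot\nu=|Y|\cos(2\theta-\alpha)\ge|Y|/2$ on $\overline{\{U>0\}}\setminus\{0\}$, for small $m$.

**Lemma 7.1.** There are $\eta,\varepsilon_0>0$ such that the following holds for small $m$ and $0<|\varepsilon|\le\varepsilon_0$. Let $W(x)=U(x+\varepsilon Y(x))$. At points of $\partial B_1\cap\{W>0\}$ we have $\varepsilon\Delta_pW<0$. At points of $\partial B_1\cap\partial\{W>0\}$ we have $\varepsilon(|\nabla W|-1)<0$.

*Proof.* Let $\tilde x=x+\varepsilon Y(x)$, and let $\Sigma$ be the level set of $U$ through $\tilde x$. The first variation formula for mean curvature gives
$$H_W(x)=H_U(\tilde x)+\varepsilon\mathcal J+O(\varepsilon^2),\qquad\mathcal J=\nu\cdot\Delta_\Sigma Y+2\kappa:\nabla_\Sigma Y .$$
The error is uniform in $m$ by (i), because $H_W(x)$ is a smooth function of $\nu(\tilde x)$, $\kappa(\tilde x)$, $\varepsilon DY$ and $\varepsilon D^2Y$. Likewise, $\mathcal J$ depends continuously on $(x,\nu,\kappa)$ and $\eta$.

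We compute $\mathcal J$ on a leaf, with $\eta=0$ and $r=1$. Put $\beta=2\theta-\alpha$. We use (7.2), $\kappa_1=-6q$, and $\Delta_\Sigma r^{-7/2}=-\frac14(21+77\cos^2\alpha)$. These give
$$\nu\cdot\Delta_\Sigma Y=-\tfrac14(21+77\cos^2\alpha)\cos\beta-7\sin\alpha\,\sin(\alpha-\beta),$$
$$2\kappa:\nabla_\Sigma Y=\frac{12\sin\alpha}{\sin2\theta}+12q\cos(\alpha-\beta)-42q\sin\alpha\sin\beta=12\cos\beta-18q\sin\alpha\sin\beta .$$
Therefore
$$\mathcal J=-\tfrac14(1+49\cos^2\alpha)\cos\beta+(7\cos\alpha-18q)\sin\alpha\sin\beta .$$
By (7.4), $0\le\sin\beta\le q\le\frac13\cos\alpha$, so $\mathcal J\le-1/5$. By (i), $\mathcal J\le-1/6$ on the level sets of $U$ when $\eta$, $m$ and $\varepsilon$ are small.

Next, $|\nabla W(x)|=s(\tilde x)\,|(I+\varepsilon DY)^T\nu(\tilde x)|$. Hence the last term of (7.1) for $W$ at $x$ differs from that for $U$ at $\tilde x$ by at most
$$C|\varepsilon|\,m\,(1+|\nabla\log s|+|\nabla\nu|).$$
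By (ii), this is $|\varepsilon|\,o(1)$. The first assertion follows.

On the free boundary, $|\nabla W|=1+\varepsilon\,\nu\cdot\partial_\nu Y+O(\varepsilon^2)$. At $\theta=\pi/4$, with $\nu=-e_\theta$, we have $\nu\cdot\partial_\nu Y=-2\eta$. The second assertion follows. ∎

By scaling, the functions
$$W^\pm_\lambda(x)=U\big(x\pm\varepsilon_0\lambda^{7/2}Y(x)\big)$$
are a strict supersolution ($+$) and a strict subsolution ($-$) in $\{|x|\ge\lambda\}$. Since $Y\cdot\nu\ge|Y|/2$, we have $W^-_\lambda\le U\le W^+_\lambda$ there, for $\varepsilon_0$ small. The first inequality is strict on $\overline{\{W^-_\lambda>0\}}$, and the second on $\overline{\{U>0\}}$.

### 7.3. Sliding

Let $u$ minimize $J$ in $B_R$ with boundary values $U$, and extend it by $U$. It is a quasi-minimum of $\int(1+|\nabla u|^p)$ with Lipschitz boundary values, so it is continuous up to $\partial B_R$ [G, Chapter 7]. We prove that $u=U$ when $m$ is small.

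Consider the inequalities
$$W^-_\lambda\le u\le W^+_\lambda\quad\text{in }\{|x|\ge\lambda\}.\tag{7.6}$$
They hold for $\lambda\ge R$. Let $\lambda_*\ge0$ be the least number such that they hold for all $\lambda>\lambda_*$. If $\lambda_*=0$, then $u=U$.

Otherwise, rescale so that $\lambda_*=1$. Then (7.6) holds for $\lambda=1$ and fails along a sequence $\lambda\uparrow1$. So there is a *contact point* in $\{1\le|x|\le R\}$. This is either a point of $\overline{\{u>0\}}$ where $u=W_1^+$, or a point of $\overline{\{W_1^->0\}}$ where $u=W_1^-$.

Lemmas 2.1 and 7.1 exclude contact in $\{1<|x|<R\}$. If $R>1$, contact on $\partial B_R$ is possible only with $W^+_1$, at a point near which $U\equiv0$. Lowering $u$ near such a point preserves the boundary values, so Lemma 2.1(b) excludes this too. Thus the contact point lies on $\partial B_1$.

Suppose that this happens along a sequence $m\to0$.

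**Lemma 7.2.** Along this sequence $u/N\to U_0$ locally uniformly, and every limit point of the sets $\{u>0\}$ lies in $\{f\ge0\}$.

Given the lemma, the contact points subconverge to a point $x\in\partial B_1$ satisfying one of the following:
$$f(x)\ge0\ \text{ and }\ U_0(x)=U_0(x+\varepsilon_0Y(x)),$$
$$f(x-\varepsilon_0Y(x))\ge0\ \text{ and }\ U_0(x)=U_0(x-\varepsilon_0Y(x)).$$
Both are impossible, since near $x$ the function $U_0$ increases strictly in the direction $Y(x)$ on $\{f\ge0\}$. Hence, for small $m$, $U$ is the unique minimizer with its boundary values in every ball $B_R$. Its free boundary is the singular cone $\{\theta=\theta_m\}$. This gives Theorem A(2), once the lemma is proved.

*Proof of Lemma 7.2.* The functions $u/N$ are locally bounded, by (7.6) and the maximum principle in $B_1$. Let $\overline u$ and $\underline u$ be their upper and lower half-relaxed limits. Put $A_t=\{\overline u\ge t\}$ for $t>0$, and let $A_0$ be the set of limit points of the sets $\{u>0\}$. We first prove that $f\ge t^3$ on $A_t$ for all $t\ge0$. By (7.5) and (7.6),
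$$f\ge t^3-C|x|^{-1/2}\quad\text{on }A_t\setminus B_2.\tag{7.7}$$

*Claim.* Suppose that $x_0\in A_t$ and $f(x_0)<t^3$. If $w$ is smooth, $\nabla w(x_0)\ne0$, and $w|_{A_t}$ has a local minimum at $x_0$, then $H_w(x_0)\ge0$.

Suppose not. We may assume that the minimum is strict and equal to $0$, and that $H_w<0$ and $f<t^3$ on a small closed ball $B$ about $x_0$. Put $\sigma=\sqrt{mN}$. By (iii), $m\ll\sigma\ll N$.

If $t>0$, choose $t'<t$ such that $U_0<t'$ on $B$ and $w>0$ on $A_{t'}\cap\partial B$, and put $\ell=t'N$. If $t=0$, put $\ell=-\sigma^2$. Let $\Lambda$ be the maximum of $(u-\ell)e^{-w/\sigma}$ over $B\cap\overline{\{u>\ell^+\}}$.

The values on $\partial B$ are at most $Ce^{-c/\sigma}$. Along a subsequence, there are points near $x_0$ with value at least $\sigma^2e^{-o(1)/\sigma}$. So the maximum is attained at an interior point $x_1$ of $B$. The function $\varphi=\ell+\Lambda e^{w/\sigma}$ then satisfies $u\le\varphi^+$ in $B$ and $u(x_1)=\varphi(x_1)$. Moreover,
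$$|\nabla\varphi|^{-m}\Delta_p\varphi=H_w+O(m/\sigma)<0 .$$

If $u(x_1)>0$, then $u(x_1)>U(x_1)$. So $x_1\in B_R$ and $u$ is $p$-harmonic near $x_1$, a contradiction. If $u(x_1)=0$, then $t=0$, $U\equiv0$ in $B$, and $|\nabla\varphi(x_1)|=\sigma|\nabla w(x_1)|<1$. This contradicts Lemma 2.1(b), and the claim is proved.

The claim and Hopf's barrier argument give a strong maximum principle. If $A_t$ lies locally on one side of a smooth minimal hypersurface and touches it at a point of $\{f<t^3\}$, then $A_t$ contains that hypersurface near the point.

Now suppose that $\inf_{A_t}f<t^3$. By (7.7), the infimum is attained on a compact set. If this set contains a point other than the origin, it contains a whole leaf. This is impossible because leaves are unbounded.

The remaining possibility is that $0\in A_t$, $t>0$, and $f>0$ on $A_t\setminus\{0\}$. Take a closed ball $B$ about the origin on which $f<t^3$. Choose a small $\xi$ with $f(\xi)<0$. The function $f(\cdot+\xi)$ has a negative minimum on $A_t\cap B$, and it is positive on $A_t\cap\partial B$. The strong maximum principle propagates this minimum along a translated leaf up to $\partial B$, a contradiction. We conclude that $\overline u\le U_0$ and $A_0\subset\{f\ge0\}$.

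For the lower bound, let $A_t'=\{\underline u\le t\}$ with $t>0$. By (7.5) and (7.6), $f\le t^3+C|x|^{-1/2}$ on $A_t'\setminus B_2$. The analogue of the claim is that $H_w(x_0)\le0$ whenever $w|_{A'_t}$ has a local maximum at $x_0$, with $\nabla w(x_0)\ne0$ and $f(x_0)>t^3$.

To prove it, suppose that $H_w(x_0)>0$, and take $t'$ slightly larger than $t$. As above, for a suitable $\Lambda>0$ the function $\varphi=t'N-\Lambda e^{-w/\sigma}$ touches $u$ from below near $x_0$. At the contact point $u<t'N<U$, so the point lies in $B_R$. We have $\Delta_p\varphi>0$. On $\{\varphi=0\}$ we have $|\nabla\varphi|=t'N|\nabla w|/\sigma>1$. This contradicts either the equation or Lemma 2.1(a).

If $\sup_{A_t'}f>t^3$, the supremum is therefore attained along a whole leaf, contrary to the bound at infinity. Hence $\underline u\ge U_0$. This proves the lemma and completes the proof of Theorem A. ∎
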